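\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}\newcommand{\CX}{\mathcal{X}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Tb}{\overline{T}}\newcommand{\Rb}{\overline{R}}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
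\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title[Fine Selmer groups of quadratic twists over $\BQ_\infty$]
{Fine Selmer groups and Tate-Shafarevich groups of almost all quadratic twists with odd Tamagawa numbers over the $\BZ_2$-extension of $\BQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an elliptic curve $E/\BQ$ which is supersingular at $2$, has odd Tamagawa numbers, and has complex multiplication or a multiplicative prime. We assume nothing about its Selmer group or its $L$-value. As $m$ runs over the products of primes $\ell$ with $a_\ell$ odd, we determine the limiting distribution of the Selmer group of $E^{(m)}$ over the cyclotomic $\BZ_2$-extension, as a module over the Iwasawa algebra. It is given by a Haar random skew-Hermitian matrix. For almost all $m$ we deduce three things. The fine Selmer group has corank zero, in agreement with a question of Greenberg. The signed Selmer groups have squarefree characteristic polynomials, with no common zero away from the two self-dual characters, in agreement with a question of Kurihara and Pollack. The dual of the Tate-Shafarevich group becomes free of rank one after inverting $2$.
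\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Take an elliptic curve $E/\BQ$ with good supersingular reduction at $p$, and write $\BQ_\infty$ for the cyclotomic $\BZ_p$-extension. The dual of the $p$-power Selmer group $\Sel(E/\BQ_\infty)$ has rank one over the Iwasawa algebra, which explains why $\Sha(E/\BQ_\infty)$ is infinite. Its finer structure depends on the fine Selmer group $\Sel_0(E/\BQ_\infty)$, the group of classes which are locally trivial everywhere. Let $e_n$ be the multiplicity of a character of order $p^n$ in $E(\BQ_\infty)\otimes\BC$, and let $\Phi_n$ be the $p^n$-th cyclotomic polynomial in a topological generator of $\Gal(\BQ_\infty/\BQ)$. Greenberg asked the following \cite[Problem 0.7]{KP}.

\begin{ques}\label{q1}
Is the characteristic ideal of the dual of $\Sel_0(E/\BQ_\infty)$ generated by $\prod_{e_n\geq1}\Phi_n^{e_n-1}$?
\end{ques}

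The power of $p$ in this ideal is the subject of Conjecture A of Coates and Sujatha \cite{CS}, which Geng and Zhai \cite{GZ} prove for all large $p$. Our subject is the zeros of the ideal. Wuthrich \cite{Wu} studied them through Euler characteristics and numerical examples. Kurihara and Pollack \cite[Problem 3.2]{KP} posed a companion problem for the two signed $p$-adic $L$-functions, and Sprung \cite{Sp2} extended it to the case $a_p\neq0$. Its algebraic form reads as follows.

\begin{ques}\label{q2}
Are all common zeros of the characteristic series of the two signed Selmer groups accounted for by points of $E(\BQ_\infty)$?
\end{ques}

Lei and Sujatha \cite{LS} related the two questions to each other, and Lei \cite{Lei} proved their analogues for Mordell-Weil groups. The affirmative cases known to us come either from a computation with an individual curve, or from a $p$-Selmer group so small that Nakayama's lemma applies. For $p=2$, the curves of Kurihara and Otsuki \cite{KO} are of the second kind. So are the twists of $y^2+y=x^3+2$ for which Deng and Li \cite{DL} obtain rank one and an infinite Tate-Shafarevich group over $\BQ_\infty$. They twist by primes $\ell$ with $a_\ell$ odd, and use congruences modulo $2$ and $4$ between Mazur-Tate elements. Adachi \cite{Ad} studies the variation of signed Iwasawa invariants under twisting.

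Once the $2$-Selmer group is large, congruences modulo $2$ cannot decide either question. Smith's distribution theorems \cite{Sm2}, and the work \cite{OAI} on Goldfeld's conjecture, describe almost all twists at the trivial character. The two questions, however, concern all points of the open unit disc, and a possible zero moves with the twist. In this paper we determine the distribution of the whole Iwasawa module in the twist families of \cite{DL}, with no bound on the $2$-Selmer group, and use it to exclude such zeros.

\subsection{Main Results}
From now on $p=2$. Put $\Gamma=\Gal(\BQ_\infty/\BQ)$ and $\Lambda=\BZ_2[[\Gamma]]$, and fix a topological generator $\gamma$ of $\Gamma$. Throughout, $E/\BQ$ is an elliptic curve such that
\begin{enumerate}
\item[(1)] $E$ has good supersingular reduction at $2$;
\item[(2)] the Tamagawa number of $E$ at every prime is odd;
\item[(3)] $E$ has complex multiplication or a prime of multiplicative reduction.
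\end{enumerate}
For example, every curve with squarefree discriminant which satisfies (1) is allowed. Let $\CP$ be the set of odd primes $\ell$ of good reduction with $a_\ell$ odd. Let $\CM$ be the set of positive squarefree products of primes in $\CP$, ordered by size. \emph{Almost all} means outside a subset of relative density zero.

Up to isomorphism, $E^{(m)}/\BQ_2$ depends only on $m$ modulo $8$. Its local Iwasawa cohomology is free of rank two over $\Lambda$. A \emph{line} is a submodule $\CC$ of rank one with torsion-free quotient. Let $\Sel^{\CC}\subset\Sel$ be the group of classes whose localization at $2$ is orthogonal to $\CC$. Signed Selmer groups, as in \cite{Ko} and \cite{Sp1}, arise by taking for $\CC$ the kernel of a Coleman map. We write $\vee$ for the Pontryagin dual.

\begin{thm}\label{main}
For almost all $m\in\CM$ the following hold.
\begin{enumerate}
\item[(i)] The group $\Sel_0(E^{(m)}/\BQ_\infty)$ is killed by a power of $2$. It is finite if $\Sel_0(E/\BQ_\infty)[2]$ is finite.
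\item[(ii)] After inverting $2$, both $\Sel(E^{(m)}/\BQ_\infty)^\vee$ and $\Sha(E^{(m)}/\BQ_\infty)[2^\infty]^\vee$ are free of rank one over $\Lambda[1/2]$. In particular, $e_n\leq1$ for all $n$.
\end{enumerate}
Fix an odd class modulo $8$ and two distinct lines $\CC,\CC'$. For almost all $m\in\CM$ in this class we also have:
\begin{enumerate}
\item[(iii)] The duals of $\Sel^{\CC}(E^{(m)}/\BQ_\infty)$ and $\Sel^{\CC'}(E^{(m)}/\BQ_\infty)$ are $\Lambda$-torsion. Their distinguished polynomials are squarefree, and the greatest common divisor of these polynomials divides $\gamma^2-1$.
\end{enumerate}
\end{thm}

Thus, for almost all $m$, Greenberg's formula holds up to a power of $2$, and it holds exactly if Conjecture A holds for the single curve $E$. Part (iii) answers Question \ref{q2} away from the two self-dual characters, where parity can force a zero. It also gives the signed analogue of Greenberg's semisimplicity conjecture \cite[\S1]{Gr}.

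Exceptions do occur. The curve $y^2+y=x^3+x^2-2x$ of discriminant $389$ satisfies (1)--(3) and has rank two, so (i) fails for $m=1$. The fine Selmer group of every twist in its family is nonzero, and its exponent exceeds any given bound for a positive proportion of $m$ (see the end of Section \ref{sec5}).

Theorem \ref{main} comes from an exact limit law. Let $*$ be the involution of $\Lambda$ inverting $\Gamma$, extended to matrices as the conjugate transpose. Put
\[\CH_r(\Lambda)=\{Y-Y^*: Y\in M_r(\Lambda)\},\qquad R_n=\Lambda/(2^n,\gamma^{2^n}-1).\]
For $A\in\CH_r(\Lambda)$, let $\CX_A$ be the quotient of $\Lambda^r$ by the first $r-1$ rows of $A$.

\begin{thm}\label{law}
Fix an odd class modulo $8$. There are $r\geq1$ and $A_0\in\CH_r(\Lambda)$ with the following property. For every $n$, as $m\in\CM$ runs over this class, the isomorphism class of $\Sel(E^{(m)}/\BQ_\infty)^\vee\otimes_\Lambda R_n$ has a limiting distribution. It is the distribution of $\CX_A\otimes_\Lambda R_n$ for $A$ Haar random in $A_0+2\CH_r(\Lambda)$.
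\end{thm}

This is a version over $\Lambda$ of the models of Poonen and Rains \cite{PR} and of \cite{BKLPR}. For odd ordinary primes, skew-Hermitian presentations of Selmer modules are due to Mazur and Rubin \cite{MR2}.

Our results have the following limits. They concern $p=2$, whereas \cite{KP} treats odd $p$. The set $\CM$ has about $X/(\log X)^{2/3}$ elements up to $X$, so we say nothing about a positive proportion of all twists. We do not prove Conjecture A. Finally, (iii) is a statement about characteristic polynomials, and a main conjecture is needed to transfer it to $2$-adic $L$-functions.

\subsection{Idea for the Proofs}
There are three ingredients.
\begin{itemize}
\item After adding auxiliary primes, the Selmer group over $R_n$ is the graph of a skew-Hermitian matrix $A(m)$. These matrices are specializations of one matrix over a group ring, so their $k$-fold differences in $m$ are divisible by $2^k$. Congruences of this kind are central in \cite{KN} and \cite{OAI}.
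\item The leading digit of a $k$-fold difference is multilinear. In its last variable it is governed by Frobenius elements, and commutators in the Galois group move it in every direction. The cochain computation adapts the variation formula for the Cassels-Tate pairing of Smith \cite{Sm1} and Morgan \cite{Mo}; see also \cite{MS} and \cite{KY}.
\item The criterion of Daboussi and K\'atai \cite{Ka}, applied $k-1$ times, reduces equidistribution to the mean value of a single multiplicative function.
\end{itemize}
The idea of reaching the $k$-th digit through a $k$-dimensional cube of twists is Smith's \cite{Sm2}. The use of twisting primes with no local cohomology goes back to Mazur and Rubin \cite{MR3}. Here the first $k-1$ directions are absorbed into the coefficient ring, so that only a first order computation and the qualitative Chebotarev theorem are needed. To finish, we show that a random matrix has the properties in Theorem \ref{main}, and that each property is already visible over some $R_n$.

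\subsection{Layout of the Paper}
Section \ref{sec2} sets up the local conditions and the auxiliary primes. Section \ref{sec3} constructs the matrices, and Section \ref{sec4} proves that they equidistribute. Theorems \ref{law} and \ref{main} are proved in Section \ref{sec5}. Appendix A contains the facts about mean values on $\CM$ that we use.

\section{Notation and Preliminaries}\label{sec2}

\subsection{General Setting}
We regard $\CM$ as a subgroup of $\BQ^\times/\BQ^{\times2}$. Products are taken in this group, and the size of an element is that of its squarefree representative. Let $\chi_m$ be the character of $\BQ(\sqrt m)$. Fix $m_0\in\CM$. Let $T$ be the $2$-adic Tate module of $E^{(m_0)}$, with Weil pairing $e$, and put $\Tb=T/2T=E[2]$.

By (1) and \cite[Proposition 12]{Se}, the group $G_{\BQ_2}$ acts on $\Tb$ through $GL_2(\BF_2)\simeq S_3$, and its inertia subgroup acts through the subgroup of order three. Hence $2$ is inert in the unique quadratic subfield of $\BQ(E[2])$. The set $\CP$ consists of the good odd primes whose Frobenius has order three on $\Tb$, so it has density $1/3$.

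For a finite set $Q$ of odd primes outside $\CP$, let $\CM_Q$ be the subgroup of those $m\in\CM$ which are squares in $\BQ_v$ for all $v\in Q\cup\{2\}$. Thus $m_0\CM_\emptyset$ is the class of $m_0$ modulo $8$.

\subsection{Group Rings}
Let $G_n=\Gal(\BQ_n/\BQ)$, where $\BQ_n\subset\BQ_\infty$ has degree $2^n$. Then $R_n=\BZ/2^n[G_n]$. For a finite subgroup $\CV\subset\CM_\emptyset$, let $D_\CV$ be the Galois group of $\BQ(\sqrt m:m\in\CV)$. It is the character group of $\CV$.

Let $R=\BZ/2^j[G]$ with $G$ a finite abelian $2$-group. This ring is local and self-injective, with socle $\BF_2$. Define $*$ and $\CH_r(R)$ as for $\Lambda$. The involution permutes the basis $\{gE_{ik}\}$ of $M_r(R)$. It follows that $\CH_r(R)$ is free over $\BZ/2^j$, that $\CH_r(R)/2=\CH_r(R/2)$, and that $\CH_r(R[D])=\CH_r(R)[D]$ if $D$ has exponent two. Moreover, if $A+A^*=0$, then the coefficients of $A$ at the fixed basis vectors are killed by $2$. Therefore
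\begin{equation}\label{even}
A+A^*=0\quad\Longrightarrow\quad (A\bmod 2^{j-1})\in\CH_r(R/2^{j-1}).
\end{equation}

The fixed ring of $*$ in $\Lambda$ is $\Lambda^+=\BZ_2[[\gamma+\gamma^{-1}-2]]$, and $\Lambda=\Lambda^+\oplus\gamma\Lambda^+$. So the elements $a+a^*$ form the maximal ideal of $\Lambda^+$, and the elements $a-a^*$ form $\delta\Lambda^+$, where $\delta=\gamma-\gamma^{-1}$.

\subsection{Local Conditions}
A \emph{coefficient module} is a finite abelian $2$-group $N$ on which $G_\BQ$ acts through some $G_n\times D_\CV$. All composition factors of $T\otimes N$ are isomorphic to $\Tb$.

\begin{lem}\label{odd}
Let $v$ be an odd prime. Either $H^i(\BQ_v,T\otimes N)=0$ for all $i$ and $N$, or the functor $N\mapsto H^1(I_v,T\otimes N)$ is exact, where $I_v$ is the inertia group. The first alternative holds for $v\in\CP$.
\end{lem}

\begin{proof}
If $E(\BQ_v)[2]=0$, the first alternative follows from local duality and the Euler characteristic formula. This covers $v\in\CP$. It also covers the additive primes of $E$, where $E(\BQ_v)[2]$ embeds in the group of components, of odd order. At any other $v$, the characters $\chi_m$ and the module $N$ are unramified. The reduction is good, or multiplicative with discriminant of odd valuation by (2). Hence $T$ is tamely ramified with torsion-free coinvariants $T_{I_v}$, and $H^1(I_v,T\otimes N)=T_{I_v}(-1)\otimes N$.
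\end{proof}

Complex conjugation acts trivially on $N$. If $T$ is free over $\BZ_2[\Gal(\BC/\BR)]$, then $H^1(\BR,T\otimes N)=0$. Otherwise $T=T^+\oplus T^-$, and
\[H^1(\BR,T^+\otimes N)\simeq N[2],\qquad H^1(\BR,T^-\otimes N)\simeq N/2N.\]
In that case our local condition at infinity is the second summand. Let $\CS^Q(N)\subset H^1(\BQ,T\otimes N)$ be the group of classes which satisfy the condition at infinity and are unramified at all odd primes outside $Q$. No condition is imposed at $2$. Put $\CS=\CS^\emptyset$.

For $R=\BZ/2^j[G_n\times D_\CV]$, with its tautological Galois action, the formula $(t\otimes a,t'\otimes b)\mapsto e(t,t')ab^*$ defines a Galois equivariant pairing on $T\otimes R$. By local duality it gives perfect Hermitian forms $\langle\ ,\ \rangle_v$ on $H^1(\BQ_v,T\otimes R)$, with values in $R$.

\begin{lem}\label{PT}
The functor $\CS^Q$ is left exact. For $R$ as above, the image of $\CS^Q(R)$ in $\bigoplus_{v\in Q\cup\{2\}}H^1(\BQ_v,T\otimes R)$ is its own orthogonal complement.
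\end{lem}

\begin{proof}
Since $H^0(\BQ,T\otimes N)=0$, the functor $H^1(\BQ,T\otimes N)$ is left exact. By Lemma \ref{odd} and the description at infinity, each nontrivial local condition is the kernel of a map to a functor which preserves injections. This proves the first claim.

Each local condition is its own orthogonal complement. Indeed, it has the right order, and it is isotropic because $\widehat{\BZ}$ has cohomological dimension one and $e$ vanishes on $T^-$. The second claim is now Poitou-Tate duality \cite[Theorem 2.3.4]{MR1}.
\end{proof}

At $2$ the groups $H^0$ and $H^2$ of $T\otimes N$ vanish, and $\dim H^1(\BQ_2,\Tb)=2$. Thus $\mathbf V=\varprojlim H^1(\BQ_2,T\otimes R_n)$ is free of rank two over $\Lambda$, and
\[H^1(\BQ_2,T\otimes N)=\mathbf V\otimes_\Lambda N.\]
The module $\mathbf V$ carries a perfect Hermitian form. A \emph{hyperbolic pair} is a pair $x,y$ with $\langle x,x\rangle=\langle y,y\rangle=0$ and $\langle x,y\rangle=1$.

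\begin{lem}\label{hyp}
The module $\mathbf V$ has a basis which is a hyperbolic pair.
\end{lem}

\begin{proof}
The indicator function $\rho$ of $\Tb\setminus\{0\}$ is an invariant quadratic form with polar form $e$. So $\xi\cup\xi=d(\rho\circ\xi)$ for every cocycle $\xi$ with values in $\Tb$. Hence for each $x\in\mathbf V$ the element $\langle x,x\rangle$ lies in the maximal ideal of $\Lambda^+$, and so has the form $a+a^*$.

Let $x'$ lift a generator of the Kummer image in $H^1(\BQ_2,T)$, which is a primitive isotropic vector. Then $\langle x',x'\rangle=a+a^*$ with $a$ in the augmentation ideal. Choose $y'$ with $\langle y',x'\rangle=1$, and write $\langle y',y'\rangle=b+b^*$. The equation $t=-a-tt^*b$ can be solved by iteration in the maximal ideal of $\Lambda$. Then $x=x'+ty'$ is primitive and isotropic. Finally choose $y''$ with $\langle y'',x\rangle=1$, write $\langle y'',y''\rangle=c+c^*$, and put $y=y''-cx$.
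\end{proof}

\subsection{Auxiliary Primes}
Put $d=\dim\CS(\BF_2)$. A set $Q$ of $d$ odd primes of good reduction for $E^{(m_0)}$ is \emph{auxiliary of level $n$} if its members split completely in $\BQ(T/2^{n+2}T)$ and $\CS(\BF_2)$ injects into $\bigoplus_{q\in Q}H^1(\BQ_q,\Tb)$. Such primes lie outside $\CP$ and are congruent to $1$ modulo $2^{n+2}$.

\begin{lem}\label{aux}
For every $n$ there is an infinite sequence of pairwise disjoint auxiliary sets of level $n$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the image of $G_\BQ$ in $GL(T)$. By the Chebotarev density theorem, it suffices to show that a class $\xi\in\CS(\BF_2)$ inflated from $\mathcal G$ is zero. If $E$ has complex multiplication, then $\mathcal G$ has a normal subgroup of order three with no fixed vector in $\Tb$. So $H^1(\mathcal G,\Tb)=0$.

Otherwise, inertia at a multiplicative prime gives a unipotent $\tau\in\mathcal G$ which is nontrivial modulo $2$. Let $\tau'$ be its conjugate by an element of order three on $\Tb$. The fixed lines of $\tau$ and $\tau'$ span $T$, so these two elements generate $SL(T)$ topologically. The class $\xi$ defines an affine action of $\mathcal G$ on $\Tb$. As $\xi$ is unramified at our prime, each of $\tau,\tau'$ fixes an affine line pointwise. The two lines are not parallel, so they meet. Hence $\xi$ vanishes on $SL(T)$. Since $\Tb^{SL(T)}=0$, we get $\xi=0$.
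\end{proof}

\section{Selmer Groups and Skew-Hermitian Matrices}\label{sec3}

\subsection{Marked Modules}
Let $m\in\CM_\emptyset$. By left exactness, for finite $\Lambda$-modules $N$ we have
\[\CS(N\otimes\chi_m)=\Hom_\Lambda(\CX_m,N),\qquad \CX_m=\CS(\Lambda^\vee\otimes\chi_m)^\vee,\]
where $\CS$ is extended to $\Lambda^\vee$ by direct limits. The module $\CX_m$ is finitely generated, because $\CS(\BF_2)$ is finite. Shapiro's lemma gives
\[\CX_m=\Sel(E^{(m_0m)}/\BQ_\infty)^\vee.\]
Indeed, over $\BQ_\infty$ our conditions away from $2$ amount to local triviality. At $2$ the Kummer map is onto, since the reduction is potentially supersingular (\cite{CG}, \cite[\S2]{Gr}). The two usual conventions for the action on a dual differ by $*$, which affects none of our statements.

Choose a hyperbolic basis $(x,y)$ of $\mathbf V$. The two coordinates of the localization at $2$ are natural maps $\CS(N\otimes\chi_m)\to N$. They are therefore given by evaluation at two elements $u_m,v_m\in\CX_m$. We call $(\CX_m,u_m,v_m)$ a \emph{marked module}. We have
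\begin{equation}\label{quot}
\Sel_0^\vee=\CX_m/(u_m,v_m),\qquad (\Sel^{\CC})^\vee=\CX_m/(c_1u_m+c_2v_m),
\end{equation}
where $c=(c_1,c_2)$ is a pair of coprime elements of $\Lambda$ depending only on $\CC$ and the basis. Distinct lines give linearly independent pairs.

If $2N=0$, then $\CS(N\otimes\chi_m)$ and its localization map do not depend on $m$ or $m_0$. Consequently $(\CX_m,u_m,v_m)$ modulo $2$ is independent of $m$, and
\begin{equation}\label{mod2}
\Sel_0(E^{(m)}/\BQ_\infty)[2]\simeq\Sel_0(E/\BQ_\infty)[2]\qquad(m\in\CM).
\end{equation}

We mark $\CX_A$ by letting $u_A$ be the last basis vector and $v_A$ the last row of $A$. The same definitions apply to matrices over $R_n$. Thus $\Hom(\CX_A,N)$ consists of the columns $z\in N^r$ with $(Az)_i=0$ for $i<r$, and the two marked elements evaluate to $z_r$ and $(Az)_r$.

\subsection{The Selmer Matrix}
Fix $n\geq2$ and an auxiliary set $Q$ of level $n$. Put $B=Q\cup\{2\}$ and $r_0=2d+1$. Let $\CV\subset\CM_Q$ be a finite subgroup, and put $R=\BZ/2^{n+1}[G_n\times D_\CV]$. For $q\in Q$ and a finite $R$-module $N$, the group $G_{\BQ_q}$ acts trivially on $T\otimes N$. Hence
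\[H^1(\BQ_q,T\otimes N)=\Hom(G_{\BQ_q},\BZ/2^{n+1})\otimes T\otimes N.\]
The first factor is free of rank two. Its cup product is perfect and alternating, being the reduction of a perfect skew-symmetric form modulo $2^{n+2}$. Thus $H^1(\BQ_q,T\otimes R)$ has a basis made of two orthogonal hyperbolic pairs, in which one vector from each pair is unramified. These two vectors span the unramified classes.

Together with Lemma \ref{hyp}, this gives orthogonal hyperbolic pairs $(x_i,y_i)$ for $1\leq i\leq r_0$, independent of $\CV$, such that
\[\bigoplus_{v\in B}H^1(\BQ_v,T\otimes N)=\bigoplus_i(Nx_i\oplus Ny_i).\]
The last pair belongs to the prime $2$. By Lemma \ref{PT}, the image of $\CS^Q(\BF_2)$ is a Lagrangian subspace of the symplectic space $\BF_2^{2r_0}$. Every Lagrangian subspace has a complement spanned by one vector from each pair. After interchanging some $x_i$ and $y_i$, we assume that the $y_i$ span such a complement.

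\begin{prop}\label{matrix}
There is a unique $\mathbf A_\CV\in\CH_{r_0}(R_n[D_\CV])$ such that, for every finite $R_n[D_\CV]$-module $N$, localization at $B$ identifies $\CS^Q(N)$ with
\[\Big\{\sum_i z_ix_i+\sum_i(\mathbf A_\CV z)_i\,y_i\ :\ z\in N^{r_0}\Big\}.\]
\end{prop}

\begin{proof}
The $x$-coordinates define a natural map $\pi_N:\CS^Q(N)\to N^{r_0}$ on finite $R$-modules. A class in the kernel of $\pi_{\BF_2}$ is locally trivial at $B$, by our choice of the $y_i$. It then lies in $\CS(\BF_2)$, and is zero because $Q$ is auxiliary. By left exactness, $\CS^Q(\BF_2)$ is the socle of $\CS^Q(R)$. So $\pi_R$ is injective. Lemma \ref{PT} gives $|\CS^Q(R)|\geq|R|^{r_0}$, and hence $\pi_R$ is bijective.

The image of $\CS^Q(R)$ is therefore the graph of a matrix $A$. Since it is isotropic, $A+A^*=0$. Every finite $R$-module is the kernel of a map between finite free modules, so left exactness shows that every $\pi_N$ is bijective. By naturality with respect to maps $R\to N$, the $y$-coordinates are always given by $A$. Now reduce modulo $2^n$ and use \eqref{even}.
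\end{proof}

For $m\in\CM_Q$ put $A(m)=\chi_m(\mathbf A_\CV)\in\CH_{r_0}(R_n)$, where $\CV$ is any finite subgroup containing $m$. By uniqueness this does not depend on $\CV$.

It will be useful to change the local bases by signs. Let $\CE=\{\pm1\}^B$, viewed as a group of diagonal matrices which are constant on the indices belonging to each prime. Put
\[\CW=\CM_Q\times\CE,\qquad A(m,s)=sA(m)s.\]
For a matrix $A$ of size $r_0$, let $A^\circ$ be obtained by deleting the rows and columns $i<r_0$ for which $y_i$ is the unramified vector.

\begin{lem}\label{present}
Mark $\CX_m$ by the basis $(x_{r_0},y_{r_0})$. For $(m,s)\in\CW$, the marked module $\CX_m\otimes R_n$ is isomorphic to $\CX_{A(m,s)^\circ}$.
\end{lem}

\begin{proof}
Let $N$ be a finite $R_n$-module. The class in $\CS^Q(N\otimes\chi_m)$ with coordinates $z$ is unramified at $Q$ exactly when $z_i=0$ for the deleted indices and $(A(m)z)_i=0$ for the other $i<r_0$. This proves the case $s=1$. The substitution $z\mapsto s_2sz$, where $s_2$ is the sign at the prime $2$, gives the general case.
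\end{proof}

\section{$2$-Adic Properties of the Selmer Matrices under Twisting}\label{sec4}

We keep $n$ and $Q$ fixed, and write $\CH=\CH_{r_0}(R_n)$.

\subsection{Higher Congruences}
On any finite subgroup of $\CW$ we have an expansion
\begin{equation}\label{fourier}
A(w)=\sum_g(-1)^{g(w)}A_g,\qquad A_g\in\CH,
\end{equation}
where $g$ runs over the homomorphisms from that subgroup to $\BF_2$. On $\CV$, this is the expansion of $\mathbf A_\CV$ in $\CH[D_\CV]$. It extends to $\CV\times\CE$ because the blocks $(v,v')$ and $(v',v)$ are both multiplied by the character $s_vs_{v'}$. In particular, all $A(w)$ lie in $A(1)+2\CH$.

Put $\Delta_hA(w)=A(hw)-A(w)$. For $1\leq k<n$, formula \eqref{fourier} gives
\begin{equation}\label{cong}
\Delta_{w_1}\cdots\Delta_{w_k}A(w)\equiv2^ka_k(w_1,\dots,w_k)\pmod{2^{k+1}\CH},
\end{equation}
where
\[a_k(w_1,\dots,w_k)=\sum_gg(w_1)\cdots g(w_k)A_g\in\CH/2\CH.\]
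So $a_k$ is a well-defined multilinear map on $\CW$, and the right side of \eqref{cong} does not depend on $w$.

\subsection{The Leading Digit}

\begin{prop}\label{key}
Let $1\leq k<n$, let $h_1,\dots,h_{k-1}\in\CM_Q$ be independent, and let $\alpha:\CH/2\CH\to\BF_2$ be a nonzero linear form. Put
\[\beta(w)=\alpha(a_k(h_1,\dots,h_{k-1},w)).\]
Suppose that $\beta$ vanishes on $\CE$. Then there are sets $\CP_1,\CP_2\subset\CP$ of positive density such that $\ell\ell'\in\CM_Q$ and $\beta(\ell\ell')=1$ for all distinct $\ell\in\CP_1$ and $\ell'\in\CP_2$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to first order.}
Let $\CV=\langle h_1,\dots,h_{k-1}\rangle$ and $\Rb=\BF_2[G_n\times D_\CV]$. Let $\overline A$ be $\mathbf A_\CV$ modulo $2$. For $w\notin\CV$, the expansion \eqref{fourier} on $\CV\times\langle w\rangle$ gives a matrix over $\Rb[\BZ/2]$. Write the generator of $\BZ/2$ as $1+\epsilon$, so that $\epsilon^2=0$. This matrix is $\overline A+\epsilon A'(w)$, where
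\[A'(w)=\sum_gg(w)A_g\,[g|_\CV]\in\CH_{r_0}(\Rb).\]
Let $g_0\in D_\CV$ be the element with $g_0(h_i)=1$ for all $i$. Let $\alpha'(Y)$ be the value of $\alpha$ on the coefficient of $[g_0]$ in $Y$. Then $\alpha'$ is a nonzero linear form on $\CH_{r_0}(\Rb)$, and $\beta(w)=\alpha'(A'(w))$.

For columns $z,z'\in\Rb^{r_0}$, let $Y[z,z']\in\BF_2$ be the coefficient of the identity in $z'^*Yz$. These linear forms in $Y$ span the dual of $M_{r_0}(\Rb)$. So we can write
\[\alpha'(Y)=\sum_jY[z_j,z_j'].\]
Put $M=\Tb\otimes\Rb$. Denote by a dot the $\BF_2$-valued pairing on $M$ obtained by taking the coefficient of the identity. All cup products of $M$-valued cochains below use this pairing. Let $\xi_z\in\CS^Q(\Rb)$ be the class with $x$-coordinates $z$, and fix cocycles $\xi_j,\xi_j'$ representing $\xi_{z_j},\xi_{z_j'}$.

\emph{Step 2: the signs.}
Let $s\in\CE$ be $-1$ at $v$ only, and let $\Pi_v$ be the projection onto the coordinates belonging to $v$. Then $A'(s)=\Pi_v\overline A+\overline A\,\Pi_v$. Proposition \ref{matrix} shows that $A'(s)[z,z']=\inv_v(\xi_z\cup\xi_{z'})$. Our hypothesis therefore says that $\sum_j\xi_j\cup\xi_j'$ has invariant zero at every $v\in B$. Its other invariants vanish because the local conditions are isotropic. By the Hasse principle for the Brauer group, there is a continuous cochain $\nu:G_\BQ\to\BF_2$ with
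\begin{equation}\label{nu}
d\nu=\sum_j\xi_j\cup\xi_j'.
\end{equation}

\emph{Step 3: a reciprocity formula.}
Choose a finite Galois extension $K/\BQ$ such that the action on $M$ and the functions $\xi_j,\xi_j',\nu$ factor through $\Gal(K/\BQ)$. Let $\Sigma$ be a finite set of places containing $B$, infinity, the bad primes of $E$ and the primes ramified in $K$. If $\sigma\in G_\BQ$ has order three on $\Tb$, then $\sigma-1$ is invertible on $M$, and we put
\[\Theta(\sigma)=\nu(\sigma)+\sum_j\big((\sigma-1)^{-1}\xi_j(\sigma)\big)\cdot\xi_j'(\sigma).\]
Let $\ell,\ell'\in\CP\setminus\Sigma$ be distinct, and suppose that $m=\ell\ell'$ is a square at every place of $\Sigma$. We claim that, for any Frobenius elements $\phi,\phi'$ at $\ell,\ell'$,
\begin{equation}\label{recip}
\beta(\ell\ell')=\Theta(\phi)+\Theta(\phi').
\end{equation}

Write $\chi_m=(-1)^\psi$, so that $G_\BQ$ acts on $\Rb[\epsilon]$ through its action on $\Rb$ multiplied by $1+\epsilon\psi$. Represent the class in $\CS^Q(\Rb[\epsilon])$ with $x$-coordinates $z_j$ by a cocycle $\xi_j+\epsilon\eta_j$. The cocycle condition says that $d\eta_j=\psi\cup\xi_j$. By \eqref{nu}, the cochain
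\[\omega=\sum_j\eta_j\cup\xi_j'+\psi\cup\nu\]
is a $2$-cocycle. We compute its local invariants.

At $v\in\Sigma$ we have $\psi=0$, so $\eta_j$ is a local cocycle. Its class at $B$ is $\sum_i(A'(m)z_j)_iy_i$. The places of $B$ therefore contribute $\sum_jA'(m)[z_j,z_j']=\beta(m)$. At $v\in\Sigma\setminus B$, both $\eta_j$ and $\xi_j'$ satisfy the local condition, so the invariant is zero. At $v\notin\Sigma\cup\{\ell,\ell'\}$, all the cochains factor through the unramified quotient, and the invariant is again zero.

On the decomposition group at $\ell$ containing $\phi$, we have $\xi_j=db_j$ with $b_j=(\phi-1)^{-1}\xi_j(\phi)$. So $\eta_j+\psi\cup b_j$ is a local cocycle. It is a coboundary by Lemma \ref{odd}. Hence $\omega$ is locally cohomologous to $\psi\cup\theta$, where $\theta=\nu+\sum_jb_j\cup\xi_j'$. By \eqref{nu}, $\theta$ is a homomorphism, and it is unramified. Since $\psi$ is ramified, the invariant at $\ell$ is $\theta(\phi)=\Theta(\phi)$. The same holds at $\ell'$. The invariants sum to zero, which proves \eqref{recip}.

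\emph{Step 4: commutators.}
Let $F$ be the field with group $G_n\times D_\CV$, and let $L=F(E[2])$. The prime $2$ has residue degree one in $F$, so $F\cap\BQ(E[2])=\BQ$. Hence $\BF_2[G_\BQ]$ maps onto $\mathrm{End}(\Tb)\otimes\Rb$. Restriction to $G_L$ gives a Galois equivariant homomorphism
\[G_L\longrightarrow\Hom_{\Rb}(\Rb^{r_0},M),\qquad\tau\longmapsto(z\mapsto\xi_z(\tau)).\]
Its image is thus $\Tb\otimes U$ for a submodule $U$ of the module of rows. If $U$ were proper, some $z\neq0$ would be killed by all of $U$, because $\Rb$ is self-injective. Then $\xi_z$ would vanish on $G_L$. This is impossible: $\Gal(L/\BQ)$ has a normal subgroup of order three with no fixed vector in $M$, so $H^1(\Gal(L/\BQ),M)=0$. The map is therefore onto.

The matrices $b^*a+a^*b$, for rows $a,b$, span $\CH_{r_0}(\Rb)$. Choose $a,b$ with $\alpha'(b^*a+a^*b)=1$. Let $t_1,t_2$ be a basis of $\Tb$, and choose $\tau_1,\tau_2\in G_L$ with
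\[\xi_z(\tau_1)=t_1\otimes az,\qquad\xi_z(\tau_2)=t_2\otimes bz\qquad\text{for all }z.\]
Define $c$ by $\tau_1\tau_2=\tau_2\tau_1c$. This commutator acts trivially on $M$, and all $\xi_j,\xi_j'$ vanish on it. So \eqref{nu} gives $\nu(\sigma c)=\nu(\sigma)+\nu(c)$ for every $\sigma$, and
\[\nu(c)=\sum_j\big(\xi_j(\tau_1)\cdot\xi_j'(\tau_2)+\xi_j(\tau_2)\cdot\xi_j'(\tau_1)\big)=\alpha'(b^*a+a^*b)=1.\]
Fix $\sigma$ of order three on $\Tb$. Then $\Theta(\sigma c)=\Theta(\sigma)+1$.

Let $f$ be $8$ times the product of the primes in $\Sigma$. Let $\CP_1$ and $\CP_2$ be the sets of primes outside $\Sigma$ whose Frobenius in $K(\mu_f)$ is conjugate to $\sigma$ and to $\sigma c$ respectively. They lie in $\CP$ and have positive density. Since $c$ is a commutator, all these primes are congruent modulo $f$. So $\ell\ell'$ is a square at every place of $\Sigma$, and \eqref{recip} gives $\beta(\ell\ell')=1$.
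\end{proof}

\subsection{Equidistribution}

\begin{thm}\label{equi}
As $(m,s)$ runs over $\CW$, ordered by the size of $m_0m$, the matrices $A(m,s)$ are equidistributed in $A(1)+2\CH$.
\end{thm}

\begin{proof}
Let $\Psi$ be a complex character of $\CH$ which is nontrivial on $2\CH$. It has order $2^{k+1}$ with $1\leq k<n$, and $\Psi(2^kY)=(-1)^{\alpha(Y)}$ for a nonzero linear form $\alpha$ on $\CH/2\CH$. Choose a linear projection $\mathrm{pr}:\CM\to\CM_Q$. For a character $\lambda$ of the finite group $\CM/\CM_Q$, define
\[f(m,s)=\lambda(m)\,\Psi(A(\mathrm{pr}(m),s))\qquad\text{on }\CM\times\CE.\]
The coset $m_0\CM_Q$ has positive density by Lemma \ref{mean}. By Weyl's criterion and orthogonality in $\lambda$, it suffices to show that every translate of $f$ has mean zero.

Put $\partial_hf(w)=f(hw)\overline{f(w)}$. We prove the following by descending induction on $j\leq k-1$: for all independent $h_1,\dots,h_j\in\CM_Q$, every translate of $\partial_{h_1}\cdots\partial_{h_j}f$ has mean zero.

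For $j=k-1$, congruence \eqref{cong} shows that this function is a constant times a character of $\CM\times\CE$, whose restriction to $\CW$ is $(-1)^\beta$. If the character is nontrivial on $\CE$, the sum over $s$ vanishes. Otherwise, by Proposition \ref{key}, it equals $-1$ on a set of primes of positive density. Its mean is then zero by Lemma \ref{mean}.

Let $j<k-1$, and let $f_1$ be a translate of $\partial_{h_1}\cdots\partial_{h_j}f$. Let $\CP'$ be the set of primes in $\CM_Q$ dividing no $h_i$. It has positive density, since a commutator in $G_\BQ$ can have order three on $\Tb$. For distinct $\ell,\ell'\in\CP'$, the function $f_1(\ell w)\overline{f_1(\ell'w)}$ is a translate of $\partial_{h_1}\cdots\partial_{h_j}\partial_{\ell\ell'}f$. It has mean zero by induction. Lemma \ref{katai} now shows that $f_1$ has mean zero.
\end{proof}

\section{Generic Twists}\label{sec5}

\subsection{The Limit Law}
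The following statement contains Theorem \ref{law}.

\begin{thm}\label{marked}
There are a hyperbolic basis of $\mathbf V$, an integer $r\geq1$ and $A_0\in\CH_r(\Lambda)$ with the following property. For every $n$, as $m$ runs over $\CM_\emptyset$, ordered by the size of $m_0m$, the isomorphism class of $(\CX_m,u_m,v_m)\otimes R_n$ has a limiting distribution. It is that of $(\CX_A,u_A,v_A)\otimes R_n$ for $A$ Haar random in $A_0+2\CH_r(\Lambda)$.
\end{thm}

\begin{proof}
Fix the pair of Lemma \ref{hyp}, and let $n\geq2$. An auxiliary set of level $n$ determines an ordering of this pair, the size $r\leq r_0$ of $A(1)^\circ$, and the class of $A(1)^\circ$ modulo $2$. There are finitely many possibilities for these data. By Lemma \ref{aux}, one of them is shared by infinitely many disjoint sets $Q_1,Q_2,\dots$.

Fix an isomorphism class of marked modules over $R_n$. By Lemma \ref{present} and Theorem \ref{equi}, it has the same relative density $\varrho$ in each $\CM_{Q_j}$, namely its probability for a uniform matrix in the common coset of $2\CH_r(R_n)$. By Lemma \ref{mean}, the events $m\in\CM_{Q_j}$ have relative density $2^{-d}$ in $\CM_\emptyset$ and are pairwise independent. So the weight
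\[\frac{2^d}{J}\sum_{j\leq J}1_{\CM_{Q_j}}\]
has mean one and variance at most $2^d/J$. Hence the upper and lower densities of our class in $\CM_\emptyset$ differ from $\varrho$ by at most $(2^d/J)^{1/2}$. Letting $J\to\infty$ gives the law at level $n$.

Lift the coset chosen at each level to a matrix over $\Lambda$. Along a subsequence of levels, the ordering and $r$ are constant and the lifts converge to some $A_0\in\CH_r(\Lambda)$. For a given $n$, the theorem follows by reducing the law from a sufficiently high level in this subsequence.
\end{proof}

\subsection{Random Skew-Hermitian Matrices}
We view elements of $\Lambda$ as power series in $\gamma-1$, and evaluate them at continuous characters $\kappa:\Gamma\to\overline{\BQ}_2^\times$. A nonzero element has finitely many zeros. The zeros of $\delta$ are simple, and they are the two characters with $\kappa^2=1$.

Let $A$ be Haar random in $A_0+2\CH_r(\Lambda)$. Its entries on and above the diagonal are independent. They are uniform in cosets of $2\delta\Lambda^+$ and $2\Lambda$ respectively. Let $P_j$ be the leading principal minor of size $j$, with $P_0=1$. For a coprime pair $c=(c_1,c_2)$, the module $\CX_A/(c_1u_A+c_2v_A)$ has a square presentation with determinant
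\[F_c=c_1P_{r-1}+c_2P_r.\]
Let $\mu_c$ be the rank over $\BF_2[[\Gamma]]$ of this module modulo $2$. It does not depend on $A$.

\begin{prop}\label{generic}
Fix $c$, and a character $\kappa_0$ with $\kappa_0^2\neq1$. Almost surely:
\begin{enumerate}
\item[(1)] $F_c(\kappa_0)\neq0$, and $P_j(\kappa_0)\neq0$ for all $j$;
\item[(2)] $P_{j-1}$ and $P_j$ have no common zero, for $1\leq j\leq r$;
\item[(3)] all zeros of $F_c$ are simple;
\item[(4)] $F_c$ is divisible by $2^{\mu_c}$ and by no higher power of $2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A_{j-1}$ be the leading block of size $j-1$. Let $a$ be the $j$-th diagonal entry, and $b$ the column above it. Then
\begin{equation}\label{rec}
P_j=aP_{j-1}+b^*\mathrm{adj}(A_{j-1})\,b.
\end{equation}

(1) The distribution of $a(\kappa_0)$ has no atoms, so \eqref{rec} gives the claim for $P_j$ by induction. The same argument applies to $F_c$ if $c_2(\kappa_0)\neq0$. Otherwise $c_1(\kappa_0)\neq0$, and we use the claim for $P_{r-1}$.

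(2) We use induction on $j$, the case $j=1$ being trivial. Condition on $A_{j-1}$, and let $\kappa$ be one of the finitely many zeros of $P_{j-1}$. Since $P_{j-2}(\kappa)\neq0$, the adjugate of $A_{j-1}(\kappa)$ has rank one. By \eqref{rec}, $P_j(\kappa)$ is the product of a nonzero linear form in $b^*(\kappa)$ and a nonzero linear form in $b(\kappa)$. Each of these two vectors has independent entries without atoms, so each factor is almost surely nonzero.

(3) If $c_2=0$, then $F_c$ is a unit times $P_{r-1}$. This is either $1$ or the series attached to $(0,1)$ in size $r-1$. So assume $c_2\neq0$. The law of $A$ is invariant under adding $2t\delta$ to a diagonal entry, for $t\in\BZ_2$. By Fubini's theorem, an event is null if, for almost every $A$, it occurs for only finitely many $t$.

Changing the last diagonal entry replaces $F_c$ by $F_c+tW$, where $W=2\delta c_2P_{r-1}\neq0$. Almost surely $F_c$ and $W$ have no common zero with $\kappa^2\neq1$: use (1) at the zeros of $c_2$, and (2) elsewhere. So if $F_c+tW$ has a multiple zero $\kappa$ with $\kappa^2\neq1$, then $t=-F_c(\kappa)/W(\kappa)$, and $\kappa$ is a zero of $F_c'W-F_cW'$. Either this series is nonzero, or $F_c/W$ is constant. In both cases there are finitely many such $t$.

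Now let $\kappa^2=1$. Write $\{r-1,r\}=\{j,j'\}$ with $j$ odd, and $F_c=fP_j+gP_{j'}$ with $\{f,g\}=\{c_1,c_2\}$. The matrix $A(\kappa)$ is alternating, so $P_j(\kappa)=0$. By (2), $P_{j-1}(\kappa)$ and $P_{j'}(\kappa)$ are nonzero. If $g(\kappa)\neq0$, then $\kappa$ is not a zero of $F_c$. If $g(\kappa)=0$, then $f(\kappa)\neq0$. Adding $2t\delta$ to the $j$-th diagonal entry changes $F_c$ by $2t\delta fP_{j-1}$ plus a multiple of $g\delta$. It therefore changes $F_c'(\kappa)$ by a nonzero multiple of $t$, and at most one $t$ gives a multiple zero.

(4) Put $\mu=\mu_c$. Write $A=A_0+2Y$ and $S=\mathrm{diag}(1,\dots,1,c_2)$. The presentation matrix is $Z_0+2SY$, where $Z_0=SA_0+c_1E_{rr}$. Let $\CK$ be the residue field of the discrete valuation ring $\Lambda_{(2)}$. Choose $U_1,U_2\in GL_r(\Lambda_{(2)})$ with
\[U_1Z_0U_2\equiv\mathrm{diag}(1_{r-\mu},0_\mu)\pmod 2.\]
Let $J_1$ consist of the last $\mu$ rows of $U_1$, and $J_2$ of the last $\mu$ columns of $U_2$. Then $2^\mu$ divides $F_c$. Up to a fixed nonzero factor, the image of $2^{-\mu}F_c$ in $\CK$ is
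\begin{equation}\label{det}
\det(C+J_1SYJ_2)
\end{equation}
for a fixed matrix $C$. If a row $z$ over $\CK$ satisfies $zZ_0=0$ and $zS=0$, then $z_i=0$ for $i<r$ and $c_1z_r=c_2z_r=0$. So $z=0$, by coprimality. Thus $J_1S$ and $J_2$ have rank $\mu$ over $\CK$, and \eqref{det} is a nonzero polynomial in $Y\in M_r(\CK)$.

Finally, $\CH_r(\Lambda)$ has the $\Lambda^+$-basis formed by the matrices $\delta E_{ii}$, $E_{ij}-E_{ji}$ and $\gamma E_{ij}-\gamma^{-1}E_{ji}$ for $i<j$. These reduce to a $\CK$-basis of $M_r(\CK)$. The coordinates of $Y$ modulo $2$ in this basis are independent and have no atoms. Hence \eqref{det} is almost surely nonzero.
\end{proof}

\subsection{Proof of the Main Theorem}
It is enough to treat the class of $m_0$ modulo $8$. We use the basis of Theorem \ref{marked}. Let $\mathbf c,\mathbf c'$ be the pairs attached to $\CC,\CC'$, and let $c$ range over $(1,0)$, $(0,1)$, $\mathbf c$ and $\mathbf c'$. Call a family $(G_c)$ with $G_c\in2^{\mu_c}\Lambda$ \emph{good} if
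\begin{enumerate}
\item[(a)] each $2^{-\mu_c}G_c$ is nonzero modulo $2$ and has only simple zeros;
\item[(b)] $G_{(1,0)}$ and $G_{(0,1)}$ have no common zero;
\item[(c)] $G_{\mathbf c}(\kappa)\neq0$ at each zero $\kappa$ of $\det(\mathbf c,\mathbf c')$ with $\kappa^2\neq1$.
\end{enumerate}
On $\Lambda\setminus2\Lambda$, the Weierstrass polynomial has locally constant degree and continuous coefficients. So goodness is an open condition on the series $2^{-\mu_c}G_c$. Moreover, the image of $G_c$ in $R_n$ determines $2^{-\mu_c}G_c$ modulo $(2^{n-\mu_c},\gamma^{2^n}-1)$ for $n\geq\mu_c$.

Let $\CA_n$ be the set of $A$ such that every family $(G_c)$ with $G_c\in2^{\mu_c}\Lambda$ and $G_c=F_c$ in $R_n$ is good. Membership in $\CA_n$ depends only on the image of $A$ over $R_n$. These sets increase, and by Proposition \ref{generic} and openness their measures tend to one. By Theorem \ref{marked}, almost every $m\in\CM_\emptyset$ therefore satisfies
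\[(\CX_m,u_m,v_m)\otimes R_n\simeq(\CX_A,u_A,v_A)\otimes R_n\]
for some $n$ and some $A\in\CA_n$. Fix such an $m$, and put $\CX^c=\CX_m/(c_1u_m+c_2v_m)$. Fitting ideals commute with base change, so the Fitting ideal of $\CX^c$ contains an element $G_c$ equal to $F_c$ in $R_n$.

We check that $2^{\mu_c}$ divides $G_c$. Modulo $2$, the marked modules $\CX_m$ are all isomorphic, and so are the $\CX_A$. Theorem \ref{marked} thus shows that they agree over $R_j/2$ for every $j$. Comparing dimensions as $j\to\infty$, we see that $\CX^c/2$ has rank $\mu_c$. Localizing at $(2)$ shows that the Fitting ideal of $\CX^c$ lies in $2^{\mu_c}\Lambda$. Hence the family $(G_c)$ is good.

(i) The module $\CX_m/(u_m,v_m)$ is killed by $G_{(1,0)}$ and $G_{(0,1)}$. By (b) these generate the unit ideal of the principal ideal domain $\Lambda[1/2]$. So the module is killed by a power of $2$. Both assertions now follow from \eqref{quot} and \eqref{mod2}.

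(ii) By (b), the localization of $\CX_m[1/2]$ at any maximal ideal is generated by $u_m$ or by $v_m$. Its rank is at least one \cite[Theorem 1.7]{Gr}, so it is free of rank one. The dual of the Tate-Shafarevich group is the kernel of the surjection
\[\CX_m\longrightarrow\big(E^{(m_0m)}(\BQ_\infty)\otimes\BQ_2/\BZ_2\big)^\vee.\]
By the theorem of Kato and Rohrlich \cite[Theorem 14.4]{Kato}, the Mordell-Weil group here is finitely generated. After inverting $2$, the kernel is thus a nonzero ideal of $\Lambda[1/2]$, and the target is cyclic. This proves (ii).

(iii) The modules $\CX^{\mathbf c}$ and $\CX^{\mathbf c'}$ are torsion, and their characteristic series divide $G_{\mathbf c}$ and $G_{\mathbf c'}$. By (a) their zeros are simple. Let $\kappa$ be a common zero. The fibre of $\CX_m$ at $\kappa$ has dimension one and is spanned by $u_m$ and $v_m$. The two combinations of $u_m,v_m$ given by $\mathbf c$ and $\mathbf c'$ both vanish in it. Hence $\det(\mathbf c,\mathbf c')$ vanishes at $\kappa$, and (c) forces $\kappa^2=1$. Theorem \ref{main} follows. \qed

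\medskip

We finally justify the remark made after Theorem \ref{main}. Suppose that $\Sel_0(E/\BQ_\infty)\neq0$. By \eqref{mod2}, the same holds for every twist in the family. So $A_0$ modulo the maximal ideal kills a nonzero $z\in\BF_2^r$ with $z_r=0$. Lift $z$ to $\BZ_2^r$ keeping $z_r=0$, and lift this alternating matrix to an alternating matrix over $\BZ_2$ which kills $z$. The lift is the value at the trivial character of some $A\in A_0+2\CH_r(\Lambda)$, and $\CX_A/(u_A,v_A)$ maps onto $\BZ_2$. By Theorem \ref{marked}, for every $n$ a positive proportion of the fine Selmer groups contain an element of order $2^n$.

\section{Appendix A: Mean Values on $\CM$}\label{app}

We use two theorems of Wirsing \cite[S\"atze 1.1 and 1.2.2]{Wi}. Let $g$ be the indicator function of the squarefree products of primes from a set of natural density $\tau>0$. Then
\[\sum_{m\leq X}g(m)\sim C_\tau\frac{X}{\log X}\prod_{\ell\leq X}\Big(1+\frac{g(\ell)}{\ell}\Big)\]
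with $C_\tau>0$. If $f$ is real and multiplicative, $|f|\leq g$, and $\sum_\ell(g(\ell)-f(\ell))/\ell$ diverges, then $\sum_{m\leq X}f(m)=o(\sum_{m\leq X}g(m))$.

Let $\mathsf M(X)$ count the elements of $\CM$ up to $X$. The first theorem gives $\mathsf M(X/a)\sim\mathsf M(X)/a$ for fixed $a$. It also shows that the events $\ell\mid m$, for finitely many $\ell\in\CP$, are independent with relative densities $1/(\ell+1)$.

\begin{lem}\label{mean}
A character of $\CM$ which equals $-1$ on a set of primes of positive density has mean zero. If $Q$ is a finite set of good odd primes outside $\CP$, then $\CM$ is equidistributed in the group of units modulo $8\prod_{q\in Q}q$, taken modulo squares.
\end{lem}

\begin{proof}
The first claim is Wirsing's second theorem. A nontrivial quadratic character of the given modulus is ramified at $2$ or at a prime of $Q$. It is therefore not the character of the quadratic subfield of $\BQ(E[2])$. By the Chebotarev density theorem it equals $-1$ on half of $\CP$, and the first claim applies.
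\end{proof}

The next lemma is the criterion of \cite{Ka}, with its proof transferred to $\CM$.

\begin{lem}\label{katai}
Let $\CE$ be a finite set, and let $f:\CM\times\CE\to\BC$ satisfy $|f|\leq1$. Let $\CP'\subset\CP$ have positive density. Suppose that $f(\ell m,s)\overline{f(\ell'm,s)}$ has mean zero for all distinct $\ell,\ell'\in\CP'$. Then $f$ has mean zero.
\end{lem}

\begin{proof}
Every sum over $m\in\CM$ below includes an average over $s$, which we omit from the notation. Take a finite set $\CB\subset\CP'$ with $L=\sum_{\ell\in\CB}1/\ell\geq1$, and let $X\to\infty$ with $\CB$ fixed. The number of primes of $\CB$ dividing $m$ has limiting mean $L+O(1)$ and variance at most $L$. By the Cauchy-Schwarz inequality,
\[L\sum_{m\leq X}f(m)=\sum_{\ell\in\CB}\ \sum_{m\leq X/\ell}f(\ell m)+O\big(L^{1/2}\mathsf M(X)\big).\]
Here the terms on the right with $\ell\mid m$ contribute $O(\sum_\ell\mathsf M(X/\ell^2))=O(\mathsf M(X))$.

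Consider the part of the double sum with $2^j\leq\ell<2^{j+1}$, and apply the Cauchy-Schwarz inequality in $m\leq X/2^j$. The terms with $\ell\neq\ell'$ are $o(\mathsf M(X))$ by hypothesis. So this part is at most
\[\mathsf M(X/2^j)^{1/2}\big(2^j\mathsf M(X/2^j)+o(\mathsf M(X))\big)^{1/2}=(2^{-j/2}+o(1))\,\mathsf M(X)\]
in absolute value. Summing over $j$ gives
\[\limsup_{X\to\infty}\frac1{\mathsf M(X)}\Big|\sum_{m\leq X}f(m)\Big|=O(L^{-1/2})\]
with an absolute constant. Since $L$ can be arbitrarily large, the mean is zero.
\end{proof}

\end{document}
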